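# Recovering unbounded magnetic and electric potentials on an arbitrary Riemannian manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every smooth compact connected Riemannian manifold with boundary of dimension $n\ge3$, the Dirichlet-to-Neumann map determines, up to gauge, a magnetic potential in $L^p$, $p>2n$, and an electric potential in $L^s$, $s>2n/3$. The potentials may be large, complex and matrix valued. For scalar potentials we give a strongly convergent reconstruction procedure. The main tool is a Carleman estimate in two variables whose weight is a Gaussian in the distance between them.

## 1. Introduction

Let $(M,g)$ be a known smooth compact connected Riemannian manifold of dimension $n\ge3$ with nonempty boundary. Let $A$ be a one-form and $q$ a function, both with values in the complex $\nu\times\nu$ matrices. We assume
$$A\in L^p(M),\qquad q\in L^{p_*}(M),\qquad 2n<p<\infty,\quad p_*=\frac{np}{n+p}.\tag{1.1}$$
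By lowering $p$, this covers every $q\in L^s$ with $s>2n/3$. The operator $H_{A,q}=-(\nabla+iA)^2+q$ is defined by the bilinear form
$$\mathfrak h(u,v)=\int_M(\nabla u+iAu)\cdot(\nabla v-iA^tv)+qu\cdot v .$$
Its transpose is $H_{-A^t,q^t}$. If $0$ is not a Dirichlet eigenvalue, the Dirichlet-to-Neumann map is defined by $\langle\Lambda_{A,q}f,v|_{\partial M}\rangle=\mathfrak h(u_f,v)$, where $u_f$ is the solution with boundary value $f$. Gauge transformations act by
$$(A^\gamma,q^\gamma)=(\gamma^{-1}A\gamma-i\gamma^{-1}d\gamma,\ \gamma^{-1}q\gamma).$$

### Previous results

Campos [2] reconstructs the magnetic field $dA$ when $\nu=1$ and $M\subset\mathbb R\times\mathbb T^d$ with $d\ge3$. He assumes that $q$ is bounded, that $A$ is smooth and supported in the interior, and that $\int A\,dx_1=0$. The strongest related results I know are the following.

- **Euclidean domains.** Krupchyk and Uhlmann [13] prove uniqueness for bounded scalar $A,q$. Haberman [10] allows unbounded $A$ on a ball in $\mathbb R^3$, provided it is small in $W^{s,3}$ with $s>0$. Salo [17] gives a reconstruction for more regular potentials.
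- **Manifolds conformal to a subset of a product.** After the smooth result [6], Krupchyk and Uhlmann [14] treat bounded scalar potentials when the transversal factor is simple, and continuous magnetic potentials when its ray transform is injective. For $A=0$ there are reconstructions [9, 12], and uniqueness for $q\in L^{n/2}$ in the simple case [5].
- **Matrix potentials.** Eskin [7] and Cekić [3] treat smooth coefficients in Euclidean and product geometries.
- **Arbitrary manifolds.** The 2026 preprints [15, 16] determine a smooth metric and a smooth $U(2)$ connection, with $q=0$, from one boundary patch. Chen, Jiang, Liu and Tao [4] determine a smooth real $q$, with $A=0$, on any given manifold.

### New results

**Theorem 1.** *Let $(A_j,q_j)$, $j=1,2$, satisfy (1.1), and suppose that $0$ is a Dirichlet eigenvalue of neither operator. If $\Lambda_{A_1,q_1}=\Lambda_{A_2,q_2}$, then $(A_2,q_2)=(A_1^\gamma,q_1^\gamma)$ for some $\gamma\in W^{1,p}(M;GL_\nu(\mathbb C))$ with $\gamma|_{\partial M}=I$.*

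**Theorem 2.** *Let $\nu=1$, assume (1.1), and suppose that $0$ is not a Dirichlet eigenvalue. The finite-dimensional minimization problems (5.1), the $m$-th of which uses $m^2$ matrix entries of $\Lambda_{A,q}$, produce pairs $(A_m,q_m)$ with*
$$\|q_m-q\|_{L^{p_*}}\to0,\qquad \inf_{\gamma|_{\partial M}=1}\|A_m-A^\gamma\|_{L^p}\to0 .$$
*In particular $dA_m\to dA$ in $W^{-1,p}$. No a priori bound on the potentials is needed.*

Theorem 2 removes the geometric, smoothness, support and moment hypotheses of [2]. It includes dimension three, and it recovers $q$ and the whole gauge class of $A$. To my knowledge, Theorem 1 is new on general manifolds already for $A=0$ and bounded $q$. It is also new on Euclidean domains for large unbounded $A$, and for discontinuous matrix-valued $A$. Unlike [15, 16], we take the metric as known and use the whole boundary.

The procedure of Theorem 2 is variational, and we claim no rate of convergence. The direct formulas in [2, §6.3] concern the nonzero toroidal Fourier modes of $dA$. These too can be obtained under much weaker hypotheses.

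**Proposition 3.** *In the setting of Theorem 2, let $M\subset\mathbb R\times\mathbb T^d$, $d\ge2$, and let $A,q$ be bounded and extended by zero. Then all nonzero toroidal Fourier modes of $dA$ are obtained from $\Lambda_{A,q}$ through the explicit formulas (6.2)–(6.3).*

### Method

We continue a mixed Green kernel, which solves one equation in $x$ and the other in $y$. This kernel, its extension from a cross, the use of solution frames, and the transfer of solutions across shrinking neighbourhoods all appear in [15, 16, 4]. Those papers estimate densities on shrinking spheres. We use none of their theorems.

The new ingredients are the Gaussian estimate of §3 and the global absorption argument of §4. Neither differentiates the potentials. The estimate is modelled on Hörmander's $L^2$ method for $\bar\partial$ and on Berndtsson's variation of Bergman spaces [1].

## 2. Preliminaries

In this section $P$ and $Q$ are operators $H_{A,q}$ of class (1.1) on a manifold without boundary. A *solution* is an $H^1_{loc}$ weak solution of the homogeneous equation.

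### 2.1 Normal form

Near any point there is an invertible matrix $h\in W^{1,p}$ with $Ph=0$. To see this, dilate a normal ball of radius $\rho$ to unit size. The norms of $A$ and $q$ become $O(\rho^{1-n/p})$. Since $L^{p/2}\subset L^{p_*}\subset W^{-1,p}$, the operator is then close to the Euclidean $-\Delta$ as a map $W^{1,p}\to W^{-1,p}$. The solution with boundary value $I$ is uniformly close to $I$.

For any invertible matrix solution $h\in W^{1,p}$,
$$h^{-1}Ph=-(\Delta+B\cdot\nabla),\qquad B=2iA^h\in L^p,\qquad q^h=i\operatorname{div}A^h-A^h\cdot A^h.\tag{2.1}$$
By elliptic bootstrapping, $h^{-1}u\in W^{2,p}_{loc}\subset C^1$ for every solution $u$, with interior estimates in terms of $\|u\|_{L^2}$. If only $Pu\in L^2$, then $h^{-1}u\in H^2_{loc}$. The same perturbation argument in $W^{2,p}$ shows that the value and gradient of $h^{-1}u$ at a point can be prescribed arbitrarily for local solutions.

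### 2.2 Propagation of smallness

For a measurable subset $Z$ of a smooth bounded domain, the Hölder and Sobolev inequalities give
$$\|1_ZBF\|_{L^2}\le C\|B\|_{L^p}\|1_ZF\|_{L^2}^{1-n/p}\|F\|_{H^1}^{n/p}.\tag{2.2}$$
On an annulus in normal coordinates take $\phi=e^{-\kappa|x|^2}$ with $\kappa$ large. The classical Carleman estimate [11, Chapter VIII] states that
$$\sum_{j=0}^2\tau^{3/2-j}\|e^{\tau\phi}\nabla^jw\|_{L^2}\le C\|e^{\tau\phi}\Delta w\|_{L^2}$$
for compactly supported $w$ and large $\tau$. By (2.2), the term $B\cdot\nabla w$ has relative size $O(\tau^{n/p-1/2})$ and can be absorbed.

The usual cutoff argument therefore gives three-ball inequalities for $P$, with exponent $(\phi(r_2)-\phi(r_3))/(\phi(r_1)-\phi(r_3))$. We use two standard consequences.

First, let $X$ be open and connected, $X_0\subset X$ open and nonempty, and $X_1\Subset X$. A chain of balls gives $\vartheta\in(0,1)$ with
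$$\|u\|_{H^1(X_1)}\le C\big(\|u\|_{L^2(X_0)}+\|Pu\|_{L^2(X)}\big)^{\vartheta}\big(\|u\|_{L^2(X)}+\|Pu\|_{L^2(X)}\big)^{1-\vartheta}.\tag{2.3}$$
In particular, solutions have unique continuation from open sets.

Second, the exponent tends to $1$ as $r_2-r_1\to0$. So for small concentric balls and any $\eta>0$, there is $\varepsilon>0$ such that solutions satisfy
$$\|u\|_{L^2(B_{r+\varepsilon})}\le C\|u\|_{L^2(B_{r-\varepsilon})}^{1-\eta}\|u\|_{L^2(B_{2r})}^{\eta}.\tag{2.4}$$

### 2.3 Extension from a cross

Let $\mathcal H_P(X)$ be the Hilbert space of solutions in $L^2(X)$. On matrix functions $K(x,y)$, let $P$ act in $x$ on the columns and $Q$ in $y$ on the rows. These actions commute.

We call $K$ a *bisolution* if it lies locally in Hilbert tensor products $\mathcal H_P(X)\otimes\mathcal H_Q(Y)$. The interior estimates then apply in both variables simultaneously. In particular $K$ is continuous.

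The next lemma is the common-basis argument used in [15, 4], where it is traced to Zeriahi.

**Lemma 4.** *Let $B_{3r}$ be a small ball. Let $Y$ be open and connected, $Y_0\subset Y$ open and nonempty, and $Y_1\Subset Y$ open. If $K$ is a bisolution on $(B_{3r}\times Y_0)\cup(B_r\times Y)$, then $K|_{B_r\times Y_1}$ extends to a bisolution on $B_{r+\varepsilon}\times Y_1$ for some $\varepsilon>0$.*

*Proof.* Choose a connected open $Y'$ that meets $Y_0$ and satisfies $Y_1\Subset Y'\Subset Y$. Choose a ball $Y''\Subset Y'\cap Y_0$.

The restriction $\mathcal H_Q(Y')\to L^2(Y'')$ is injective. It is a product of arbitrarily many restriction maps, each Hilbert–Schmidt by local boundedness of solutions. Hence its singular values satisfy $\sum\mu_j^\alpha<\infty$ for every $\alpha>0$. Let $e_j$ be an orthonormal basis of singular vectors, and put
$$c_j(x)=\mu_j^{-2}\int_{Y''}K(x,y)\overline{e_j(y)}\,dy.$$
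These are solutions, and $\|c_j\|_{L^2(B_{2r})}\le C/\mu_j$. On $B_r$ they are the coefficients of $K(x,\cdot)$ in the basis $e_j$, so $\|c_j\|_{L^2(B_{r-\varepsilon})}\le C_\varepsilon$.

By (2.3), $\|e_j\|_{L^2(Y_1)}\le C\mu_j^\vartheta$. By (2.4) with $\eta=\vartheta/2$, $\|c_j\|_{L^2(B_{r+\varepsilon})}\le C\mu_j^{-\vartheta/2}$. Thus $\sum c_j\otimes e_j$ converges to the required extension. ∎

## 3. A Carleman estimate in two variables

In this section $D$ is a smooth bounded domain in a complete, simply connected $n$-manifold with negative sectional curvature. Let $d=d(x,y)$ be the distance and $\sigma=d^2/2$. Fix a smooth $\psi$ with $\nabla^2\psi>0$ and $\nabla\psi\neq0$ on $\overline D$. Let
$$\mathcal P=\Delta_x+B_1(x)\cdot\nabla_x,\qquad \mathcal Q=\Delta_y+B_2(y)\cdot\nabla_y,\qquad B_1,B_2\in L^p(D),$$
acting on columns and rows respectively. Our goal is the following maximum principle, which is uniform in $k$.

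**Proposition 5.** *Let $O\subset D$ be open, and let $a^0\in H^2_{loc}(O_y;L^2(D_x))$ satisfy $\mathcal Qa^0=0$. Put*
$$n_k(y)=\inf_{w\in H^2_0(D)}\big\|e^{k\sigma(\cdot,y)/2}\big(a^0(\cdot,y)+\mathcal Pw\big)\big\|_{L^2(D)}.$$
*Let $\theta=\theta_0^2$ with $\theta_0\in C_c^\infty(O;\mathbb R)$, and let $S=\operatorname{supp}\nabla\theta_0$. There are $C$ and $\lambda_0$ such that, for $\lambda\ge\lambda_0$ and $k\ge k_0(\lambda)$,*
$$\int\theta^2e^{\lambda\psi}n_k^2\,dy\le C\int_Se^{\lambda\psi}n_k^2\,dy.$$

**Notation.** Set
$$\Phi=k\sigma+\lambda\psi(y),\qquad \omega=(k+k^2d^2)^{1/2}.$$
We write $\|\cdot\|$ for the $L^2(e^\Phi dV)$ norm and $\|\cdot\|_0$ for unweighted $L^2$ norms. In either variable, $\Delta^*=e^{-\Phi}\Delta e^\Phi$ is the formal adjoint of $\Delta$.

Constants in $\lesssim$ are independent of $k$ and $\lambda$. We always take $\lambda$ large and then $k$ large depending on $\lambda$. In particular $k\ge\lambda^2$, so that $|\nabla\Phi|\lesssim\omega\lesssim k$.

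Let $\mathsf T$ be parallel transport from $y$ to $x$. The symbol $\perp$ denotes the component orthogonal to the geodesic joining them. For functions $a,b$ on $D\times D$ define
$$E=\nabla_xb+\mathsf T\nabla_ya,$$
$$\mathcal G_0=\|\Delta_y^*a\|^2+\|\Delta_x^*b\|^2+k\|E\|^2+k\|d\,\nabla_y^\perp a\|^2+\lambda\|\nabla_ya\|^2,$$
$$\mathcal G=\mathcal G_0+\lambda^{3/2}k\|a\|^2.$$

**Proposition 6.** *Fix a compact set $Y\subset D$. Let $a\in H^2(D_y;L^2(D_x))$ and $b\in L^2(D_y;H_0^2(D_x))$ vanish for $y\notin Y$, and suppose $\Delta_x^*a=0$. Then, for $\lambda\ge\lambda_0$ and $k\ge k_0(\lambda)$,*
$$\mathcal G\lesssim\|\mathcal Qa-\mathcal Pb\|^2.$$

We prove Proposition 6 in §§3.1–3.5 and deduce Proposition 5 in §3.6.

### 3.1 Integration by parts

We need two facts about $\sigma$. The first is
$$\nabla^2\sigma\big((v,w),(v,w)\big)\ge|v-\mathsf Tw|^2+c\,d^2|w^\perp|^2 .\tag{3.1}$$
Indeed, let $J$ be the Jacobi field with $J(0)=w$ and $J(1)=v$. By the second variation formula, the left side is at least $\int_0^1|J'|^2+cd^2\int_0^1|J^\perp|^2$. The first integral is at least $|v-\mathsf Tw|^2$. The second dominates $|w^\perp|^2$, by equivalence of norms on Jacobi fields and compactness.

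Second, in normal coordinates $\sigma=\frac12|x-y|^2+O((|x|+|y|)^4)$. Hence all third covariant derivatives of $\sigma$ are $O(d)$. Consequently each of the blocks $\nabla_x^2\sigma$, $\nabla_y^2\sigma$, $\nabla_x\nabla_y\sigma$ has squared Hilbert–Schmidt norm $n+O(d^2)$.

Let $u\in H_0^2(D)$ depend on one variable, the other being frozen. Then
$$\|\nabla u\|^2=\|\nabla(e^{\Phi/2}u)\|_0^2+\int\big(\tfrac14|\nabla\Phi|^2+\tfrac12\Delta\Phi\big)|u|^2e^\Phi=\|\nabla u+u\nabla\Phi\|^2+\int\Delta\Phi\,|u|^2e^\Phi .$$
Since $\Delta\Phi\ge nk$, this gives
$$nk\|u\|^2\le\|\nabla u\|^2,\qquad \|\omega u\|+\|\nabla(e^{\Phi/2}u)\|_0\lesssim\|\nabla u\|.\tag{3.2}$$
Apply (3.2) to $\omega u$, using $|\nabla\omega|\le k$. Together with the elliptic estimate in $H_0^2$, this gives
$$\|\omega^2u\|+\|e^{\Phi/2}u\|_{H^2}+\|e^{\Phi/2}\nabla u\|_{H^1}\lesssim\|\Delta u\|+\|\omega\nabla u\|.\tag{3.3}$$

With $v=e^{\Phi/2}u$, the standard Carleman commutator identity reads
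$$\|\Delta u\|^2-\|\Delta^*u\|^2=\int4\nabla^2\Phi(\nabla v,\nabla\bar v)+\big(\nabla^2\Phi(\nabla\Phi,\nabla\Phi)-\Delta^2\Phi\big)|v|^2 .$$
Using $e^{\Phi/2}\nabla u=\nabla v-\frac12v\nabla\Phi$ and one more integration by parts, it becomes
$$\begin{aligned}\|\Delta u\|^2={}&\|\Delta^*u\|^2+4\int\nabla^2\Phi(\nabla u,\nabla\bar u)e^\Phi\\&-\int\big(2|\nabla^2\Phi|^2+2\operatorname{div}\nabla^2\Phi\cdot\nabla\Phi+\Delta^2\Phi\big)|u|^2e^\Phi.\end{aligned}\tag{3.4}$$

For the mixed term, apply $\Delta_y$ to the equation $\Delta_x^*a=0$. With $X=4(\nabla_x\nabla_y\Phi)\nabla_ya+2(\nabla_x\Delta_y\Phi)a$, the result is
$$\Delta_x^*\Delta_ya=-e^{-\Phi}\operatorname{div}_x(e^\Phi X)+2\nabla_y\Delta_x\Phi\cdot\nabla_ya+\big(\Delta_x\Delta_y\Phi-2|\nabla_x\nabla_y\Phi|^2\big)a.$$
Pair this with $b$, first for $b\in C_c^\infty$ and then by density. By (3.2) and the second fact about $\sigma$,
$$\langle\Delta_ya,\Delta_xb\rangle=4\int\nabla_x\nabla_y\Phi(\nabla_x\bar b,\nabla_ya)e^\Phi-2nk^2\langle a,b\rangle+O(\|\nabla_ya\|\|\nabla_xb\|).$$

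Now expand $\|\Delta_ya-\Delta_xb\|^2$ using this identity and (3.4). The Hessian terms combine into $4\nabla^2\Phi$ evaluated on $(\nabla_xb,-\nabla_ya)$, to which (3.1) applies. The errors are $O(\|\nabla_ya\|^2+\|\nabla_xb\|^2+\lambda k\|a\|^2)$. Since $\lambda\|\nabla_xb\|^2\lesssim\mathcal G$, we obtain
$$\begin{aligned}\|\Delta_ya-\Delta_xb\|^2\ge{}&\|\Delta_y^*a\|^2+\|\Delta_x^*b\|^2+ck\|d\,\nabla^\perp_ya\|^2+c\lambda\|\nabla_ya\|^2\\&+4k\|E\|^2-2nk^2\|b-a\|^2-C\lambda^{-1/2}\mathcal G.\end{aligned}\tag{3.5}$$
The main task is to absorb the term $2nk^2\|b-a\|^2$.

### 3.2 Second-order bounds

We claim that
$$\|\Delta_ya\|^2+\|\Delta_xb\|^2+\|\omega\nabla_ya\|^2+\|\omega\nabla_xb\|^2\lesssim k\mathcal G.\tag{3.6}$$
The first two terms are bounded by (3.4) and (3.2). For the third, put
$$G=\nabla_y\Phi,\qquad T=(k\mathcal G)^{1/2},\qquad I_1=\||G|^2a\|,\qquad I_2=\||G|\nabla_ya\|.$$
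The identity $\Delta_y^*a-\Delta_ya=2G\cdot\nabla_ya+(|G|^2+\Delta_y\Phi)a$ gives
$$2\|G\cdot\nabla_ya\|\le I_1+CT.$$
Moreover,
$$\operatorname{Re}\langle\Delta_ya,|G|^2a\rangle=-I_2^2+\tfrac12\int|a|^2\Delta_y(|G|^2e^\Phi)=-I_2^2+\tfrac12I_1^2+O(T^2),$$
so $I_1\le\sqrt2I_2+CT$. Since $G=k\nabla_y\sigma+O(\lambda)$,
$$I_2\le\|G\cdot\nabla_ya\|+k\|d\,\nabla_y^\perp a\|+CT\le I_2/\sqrt2+CT.$$
This bounds the third term in (3.6). The fourth follows from $\omega|\nabla_xb|\le Ck|E|+\omega|\nabla_ya|$.

Put $\delta=\lambda^{-1/2}$. By (3.3) and (3.6), the region away from the diagonal is negligible:
$$\|1_{d\ge\delta}(a,b)\|^2\le C_\lambda k^{-3}\mathcal G,\qquad \|1_{d\ge\delta}(\nabla_ya,\nabla_xb)\|^2\le C_\lambda k^{-1}\mathcal G.\tag{3.7}$$

### 3.3 The flat model

On $\mathbb R^n_z$ put $\partial^\pm=\partial_z\pm kz/2$ and $\Box=\partial^+\cdot\partial^+$. We have
$$\|\partial^-w\|_0^2=\|\partial_zw\|_0^2+\tfrac14\|kzw\|_0^2+\tfrac{nk}2\|w\|_0^2.$$
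Let $\|\cdot\|_-$ be the norm dual to $\|\partial^-\cdot\|_0$.

**Lemma 7.** *Let $s,u\in H^1(\mathbb R^n)$ have compact support, let $\eta,\beta\in\mathbb R^n$, and put $e=\partial^-s+(i\eta-\beta)u$. Then*

(a) $(n-1)k\|s\|_0^2\le\|e\|_0^2$;

(b) $|\beta|\,\|u\|_0^2\le2k^{-1/2}\|e\|_0\|\partial^-u\|_0$;

(c) $\|\partial^-s\|_0+|\eta|\,\|u\|_0\le C_0\big(\|e\|_0+\|\Box s\|_-+|\beta|\,\|u\|_0\big)$, *with $C_0=C_0(n)$.*

*Proof.* The creation operators $c_j=-k^{-1/2}\partial_j^-$ commute and satisfy $[c_j^*,c_l]=\delta_{jl}$. Thus $\|c_jw\|_0^2=\|w\|_0^2+\|c_j^*w\|_0^2$. These relations are preserved by a unitary change of the index $j$.

After such a change, $i\eta-\beta=(\mu,0,\dots,0)$ with $\mu\ge|\beta|$. Then $e_j=-k^{1/2}c_js$ for $j\ge2$, which proves (a). Also
$$\mu\|u\|_0^2=\langle e_1,u\rangle+k^{1/2}\langle s,c_1^*u\rangle,$$
which together with (a) proves (b).

For (c), we may move $\beta u$ into $e$ and assume $\beta=0$. A real rotation, which preserves $\Box$, makes $\eta$ parallel to the first axis. Then $k^{-1/2}\|e\|_0$ bounds $\|s\|_0$ and $\|c_j^*s\|_0$ for $j\ge2$. It remains to bound $v=c_1^*s$.

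Let $R=(n+\sum c_jc_j^*)^{-1/2}$. The Hermite expansion gives $\|Rc_j^*\|\le1$ and
$$\|v\|_0^2\le n\sum_j\|Rc_j^*v\|_0^2+\|s\|_0^2,$$
where the last term bounds the ground-state component of $v$. Now use
$$c_j^*v=c_1^*c_j^*s\quad(j\ge2),\qquad c_1^*v=k^{-1}\Box s-\sum_{j\ge2}c_j^*c_j^*s,$$
and $\|R\Box s\|_0=k^{1/2}\|\Box s\|_-$. This bounds $\|\partial^-s\|_0$, and hence also $i\eta u=e-\partial^-s$. ∎

### 3.4 Freezing the coefficients

Choose points $y_j\in Y$ such that the balls $B(y_j,3\delta)\subset D$ have bounded overlap, and cutoffs with the following properties:

- $\theta_j\in C_c^\infty(B(y_j,\delta))$ and $\sum\theta_j^2=1$ on $Y$;
- $\chi_j\in C_c^\infty(B(y_j,3\delta);[0,1])$ and $\chi_j=1$ on $B(y_j,2\delta)$;
- their derivatives of order $l$ are $O(\delta^{-l})$.

Put $\zeta_j=\chi_j(x)\theta_j(y)$. Note that $\nabla_x\zeta_j$ is supported in $\{d\ge\delta\}$.

On the $j$-th patch use normal coordinates at $y_j$ for both variables. Put $z=x-y$ and $\mathsf D=\partial_x+\partial_y$. In the variables $(z,y)$, the derivative $\partial_z$ is $\partial_x$, and $\mathsf D$ is differentiation in $y$ at fixed $z$. Define
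$$u_j=\zeta_je^{\Phi/2}a,\qquad v_j=\zeta_je^{\Phi/2}b,\qquad s_j=v_j-u_j,\qquad\beta_j=\tfrac\lambda2\nabla\psi(y_j),$$
$$e_j=\partial^-s_j+(\mathsf D-\beta_j)u_j,\qquad \mathcal S=k\sum_j\big(\|\partial^-s_j\|_0^2+\|\mathsf Du_j\|_0^2\big).$$
The sum $\mathcal S$ is finite by interior regularity for $\Delta_x^*a=0$. After a Fourier transform in $y$ at fixed $z$, Lemma 7 applies at almost every frequency $\eta$.

On each patch the metric is Euclidean up to $O(\delta)$, and the Christoffel symbols are $O(\delta)$. Using also $\nabla_x\sigma=-\mathsf T\nabla_y\sigma$, we get
$$\mathsf T=I+O(\delta d),\qquad\partial_x\sigma=z+O(\delta d),\qquad\mathsf D\sigma=O(\delta d^2).$$
Write $E$ in covector components. A direct computation gives $e_j=\zeta_je^{\Phi/2}E+r_j$, where
$$\begin{aligned}r_j={}&\zeta_je^{\Phi/2}(I-\mathsf T)\partial_ya+\tfrac k2(\partial_x\sigma-z)s_j+\tfrac k2(\mathsf D\sigma)u_j\\&+\big(\tfrac\lambda2\partial\psi-\beta_j\big)u_j+e^{\Phi/2}\big(b\,\partial_x\zeta_j+a\,\partial_y\zeta_j\big).\end{aligned}$$
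By (3.3), (3.6) and (3.7),
$$k\sum\|r_j\|_0^2\lesssim\delta^2(\mathcal G+\mathcal S)+k(\lambda^2\delta^2+\delta^{-2})\|a\|^2+C_\lambda k^{-2}\mathcal G\lesssim\lambda^{-1}\mathcal S+\lambda^{-1/2}\mathcal G.\tag{3.8}$$

Next we estimate $\Box s_j$. For a test function $w$, put $w'=e^{-\Phi/2}\bar w$. Since $\Delta_x^*a=0$, for almost every $y$ we have
$$\int\nabla_x(e^{\Phi/2}s_j)\cdot\nabla_xw'\,dV_x=\int\big(-\zeta_j\Delta_x^*b\cdot w'+(b-a)\cdot[\Delta_x,\zeta_j]w'\big)e^\Phi dV_x.$$
The left side differs from $-\langle\Box s_j,w\rangle$ by $O(\delta\|\partial^-s_j\|_0\|\partial^-w\|_0)$. On the right use $\|w\|_0\le k^{-1/2}\|\partial^-w\|_0$ for the first term and (3.7) for the second. This gives
$$k\sum\|\Box s_j\|_-^2\lesssim\mathcal G+\lambda^{-1}\mathcal S.\tag{3.9}$$

Lemma 7(c), (3.8) and (3.9) imply $\mathcal S\lesssim\mathcal G+\lambda^{-1}\mathcal S+\lambda^2k\|a\|^2$. Therefore $\mathcal S\lesssim\lambda^{1/2}\mathcal G$. Inserting this back into (3.8) and (3.9) yields
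$$k\sum\|e_j\|_0^2\le k\|E\|^2+C\lambda^{-1/4}\mathcal G,\qquad k\sum\|\Box s_j\|_-^2\lesssim\mathcal G.\tag{3.10}$$
Lemma 7(a) and (3.7) now give
$$(n-1)k^2\|b-a\|^2\le k\|E\|^2+C\lambda^{-1/4}\mathcal G.\tag{3.11}$$

Since $\partial^-u_j=\mathsf Du_j-\partial_yu_j-kzu_j/2$, inequality (3.2) gives
$$\sum\|\partial^-u_j\|_0^2\lesssim\mathcal S/k+\|\nabla_ya\|^2.$$
As $|\beta_j|\gtrsim\lambda$, Lemma 7(b), (3.7) and (3.10) give
$$\lambda^{3/2}k\|a\|^2\lesssim k\|E\|^2+\lambda\|\nabla_ya\|^2+\lambda^{-1/4}\mathcal G.$$
Hence $\mathcal G\lesssim\mathcal G_0$.

Finally, insert (3.11) into (3.5). The coefficient of $k\|E\|^2$ becomes $4-\frac{2n}{n-1}$, which is positive exactly when $n>2$. We conclude that
$$\mathcal G\lesssim\|\Delta_ya-\Delta_xb\|^2.\tag{3.12}$$

### 3.5 The first-order terms

It remains to show that $\|B_1\cdot\nabla_xb\|^2+\|B_2\cdot\nabla_ya\|^2$ is a small multiple of $\mathcal G$. By (2.2), (3.3), (3.6) and (3.7), the region $\{d\ge\delta\}$ contributes at most $C_\lambda k^{2n/p-1}\mathcal G$. This is small because $p>2n$.

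For the region $\{d<\delta\}$, put $\omega_0=(k+k^2|z|^2)^{1/2}$. On the $j$-th patch put $B=(|B_1|+|B_2|)1_{B(y_j,3\delta)}$. Then
$$\|B\|_{L^{2n}}\le\kappa:=C\delta^{1/2-n/p}.$$
The contribution of this region is at most a constant times
$$\sum_j\Big(\big\|B(x)(|\partial_xv_j|+\omega_0|v_j|)\big\|_0^2+\big\|B(y)(|\partial_yu_j|+\omega_0|u_j|)\big\|_0^2\Big).\tag{3.13}$$
The terms involving $\nabla\theta_j$ are covered by (3.13), since $\sum|\nabla\theta_j|^2\lesssim\omega^2$.

Let $(\xi,\eta)$ be dual to $(z,y)$, and put $m=\min(|\xi|,|\eta|)$. Sobolev's inequality can be applied either in $z$ or in $y$. Splitting $\hat F$ according to which of $|\xi|,|\eta|$ is smaller gives
$$\|B(x)F\|_0\lesssim\kappa\|m^{1/2}\hat F\|_0,\qquad\|B(x)^2F\|_0\lesssim\kappa^2\|m\hat F\|_0.\tag{3.14}$$
The same inequalities hold for $B(y)$, with $m$ replaced by $|\eta|$.

Split each function into a low part, where $|\eta|\le2C_0|\beta_j|$, and a high part. This splitting commutes with derivatives and with $\omega_0$. By (3.14) and (3.2), the low parts contribute to (3.13) at most
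$$C\kappa^2\lambda\big(\|\nabla_xb\|^2+\|\nabla_ya\|^2\big)\lesssim\kappa^2\mathcal G.$$

For the high parts, the last term in Lemma 7(c) is absorbed. Thus
$$\|m\hat v_j^{hi}\|_0+\||\eta|\hat u_j^{hi}\|_0\lesssim\|e_j\|_0+\|\Box s_j\|_-.$$
By (3.14) and the Cauchy–Schwarz inequality,
$$\|B(x)\partial_xv_j^{hi}\|_0^2+\|B(x)\omega_0v_j^{hi}\|_0^2\lesssim\kappa^2\|m\hat v_j^{hi}\|_0\big(\|\partial_x^2v_j\|_0+\|\omega_0^2v_j\|_0\big).$$
The same bound holds with $B(y),u_j,\partial_y,|\eta|$ in place of $B(x),v_j,\partial_x,m$. The squares of the first factors sum to $O(\mathcal G/k)$ by (3.10). The squares of the second factors sum to $O(k\mathcal G)$ by (3.3) and (3.6).

So (3.13) is $O(\kappa^2\mathcal G)$, and $\kappa\to0$ as $\lambda\to\infty$. Together with (3.12), this proves Proposition 6. ∎

### 3.6 Proof of Proposition 5

Fix $y$. For $w\in H_0^2(D_x)$, (3.2) and (3.4) give
$$\|\Delta w\|^2\ge(2k-C)\|\nabla w\|^2.$$
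By (3.3) and (2.2), it follows that
$$\|B_1\cdot\nabla w\|\le Ck^{n/p-1/2}\|\Delta w\|\le\tfrac12\|\Delta w\|.$$

By the Lax–Milgram theorem, for each $F\in L^2(D)$ there is a unique $w\in H_0^2$ with $F+\mathcal Pw\perp\Delta H_0^2$ in the weighted space. Moreover $\|F+\mathcal Pw\|\le4\|F\|$, and $F+\mathcal Pw$ depends only on $F$ modulo $\mathcal PH_0^2$. The solution operator depends smoothly on $y$, because the weight does.

Apply this to $F=a^0(\cdot,y)$. We obtain $w\in H^2_{loc}(O;H_0^2(D))$ and $a=a^0+\mathcal Pw$ such that
$$\Delta_x^*a=0,\qquad n_k(y)\le\|e^{k\sigma/2}a(\cdot,y)\|_{L^2}\le4n_k(y).$$
With $b=\mathcal Qw$ we have $\mathcal Qa=\mathcal Pb$. Let $\mathcal G$ now refer to the pair $(\theta a,\theta b)$. Proposition 6 gives
$$\mathcal G\lesssim\|[\mathcal Q,\theta]a\|^2.$$

Put $\alpha=\|1_S(y)a\|$ and $\varphi=4|\nabla\theta_0|^2$, so that $|\nabla\theta|^2=\varphi\theta$. In the integral $I=\int\varphi\theta|\nabla_ya|^2e^\Phi$, write $\theta\nabla_ya=\nabla_y(\theta a)-a\nabla\theta$ and integrate the first term by parts. By (3.6),
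$$I\lesssim\big((k\mathcal G)^{1/2}+I^{1/2}\big)\alpha.$$
By Sobolev's inequality and (3.2),
$$\|(B_2\cdot\nabla\theta)a\|^2\lesssim\||B_2|^2\theta a\|\,\alpha\lesssim\mathcal G^{1/2}\alpha.$$
Thus $\mathcal G\lesssim(k\mathcal G)^{1/2}\alpha+\alpha^2$. It follows that $k\|\theta a\|^2\le\mathcal G\lesssim k\alpha^2$, which proves the proposition. ∎

## 4. Proof of Theorem 1

### 4.1 Representing one Green function by the other

Let $\Omega$ be the double of $M$, with a smooth extension of $g$. The set $U_0=\Omega\setminus M$ is connected. Extend the potentials by zero and put $P_j=H_{A_j,q_j}+t1_{U_0}$.

These operators $H^1(\Omega)\to H^{-1}(\Omega)$ are Fredholm of index zero. They are invertible for large $t$. Otherwise, Gårding's inequality would show that $L^2$-normalized null vectors have a subsequence converging, as $t\to\infty$, to a nonzero Dirichlet null solution in $M$. Fix such a $t$.

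Let $G_j=P_j^{-1}$. Off the diagonal, its kernel is a bisolution for $(P_j,P_j^t)$. We have
$$G_1(x,y)=G_2(x,y)\qquad(x,y\in U_0,\ x\ne y).\tag{4.1}$$
Indeed, let $F$ be supported in $U_0$, and replace $G_1F$ inside $M$ by the $P_2$-solution with the same boundary value. Since the Dirichlet-to-Neumann maps agree, the result is $G_2F$.

Fix a small ball $W\Subset U_0$ and an open neighbourhood $M'$ of $M$ with $\overline{M'}\cap\overline W=\emptyset$. Put $P=P_1$, $Q=P_2^t$ and $\sigma=d_g^2/2$. We shall continue the bisolution
$$K(x,y)=G_2(x,y),\qquad x\in W,\ y\ne x.$$

For $y\notin\overline W$, say that a matrix function $a\in L^2(\Omega)$ *represents* $y$ if $G_1a=K(\cdot,y)$ on $W$. One representative is $P(\chi G_2(\cdot,y))$, where $\chi$ equals $1$ near $\overline W$ and is supported close to it. Define
$$N_k(y)=\min\big\{\|e^{k\sigma(\cdot,y)/2}a\|_{L^2(\Omega)}: a\text{ represents }y\big\},\qquad N_k(V)=\|N_k\|_{L^2(V)}.$$
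The minimizer $a_k(\cdot,y)$ is an orthogonal projection of the representative above, so it depends continuously on $y$. The numbers $N_k(y)$ increase with $k$, and $N_k(y)\le Ce^{Ck}$ locally uniformly.

Call an open set $V\Subset\Omega\setminus\overline W$ *good* if for every $\varepsilon\in(0,1)$ there is $C_\varepsilon$ with
$$N_k(V)\le C_\varepsilon k^{n/4}+\varepsilon N_{\varepsilon k}(M')\qquad(k\ge1).\tag{4.2}$$
It suffices to check this for large $k$. Finite unions of good sets are good.

Every point of $U_0\setminus\overline W$ has a good neighbourhood. Indeed, let $y$ be near such a point, and let $\chi_k$ be a cutoff at scale $k^{-1/2}$ about $y$. By (4.1), $P((1-\chi_k)G_1(\cdot,y))$ represents $y$. The coefficients are smooth in $U_0$, so the usual Green function bounds show that this representative is $O(k^{n/2})$. Hence $N_k(y)\le Ck^{n/4}$.

Let $U$ be the connected component containing $U_0$ of the union of $U_0$ and all good sets. We will prove that $U=\Omega$.

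### 4.2 Two lemmas

**Lemma 8.** *$K$ extends to a bisolution on $\{(x,y):x\ne y,\ x\in U\text{ or }y\in U\}$.*

*Proof.* We first treat $y\in U$. For $y\in U_0$ use $G_1$. Now let $V$ be a small good ball. By (4.2) and the exponential bound, $N_k(V)=O(e^{\varepsilon k})$ for every $\varepsilon>0$.

Let $X\Subset\Omega\setminus\overline V$ be a connected open set containing $W$. For $y\in V$ we have $\|a_k(\cdot,y)\|_{L^2(X)}\le e^{-ck}N_k(y)$. The function $G_1(a_{k+1}-a_k)$ vanishes on $W$. So (2.3) gives, for $X_1\Subset X$,
$$\|G_1(a_{k+1}-a_k)\|_{L^2(X_1\times V)}\le Ce^{-c\vartheta k}N_{k+1}(V).$$
This is summable in $k$. Hence $G_1a_k$ converges to an extension of $K$ that solves the equation in $x\in\Omega\setminus\overline V$.

Pair the extension in $y$ with any element of $\mathcal H_Q(V)^\perp$. The result is a $P$-solution vanishing on $W$, hence zero. Thus the extension is a bisolution. These extensions agree with one another by unique continuation in $x$.

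Next let $U'\Subset U$ be a connected open set containing $\overline W$. Take $\chi\in C_c^\infty(U)$ equal to $1$ near $\overline{U'}$. For $x\in U'$ put
$$K'(x,\cdot)=-Q^{-1}[Q,\chi]K(x,\cdot).$$
This solves the equation in $x$, and for $x\in W$ it equals $(1-\chi)G_2(x,\cdot)$. By unique continuation in $x$, $K'=(1-\chi(y))K$ on $U'\times U$.

For $y\notin\operatorname{supp}\chi$, the function $K'$ also solves the equation in $y$. So it extends $K$ to those $y$. Unique continuation in $x$ shows that the extension does not depend on $U'$ or $\chi$. ∎

**Lemma 9.** *Let $\mathcal C\subset\Omega\setminus\overline W$ be compact with connected complement, and let $Y$ be a compact subset of its interior. Suppose $K$ extends to a bisolution near $(\Omega\setminus\mathcal C)\times Y$. Let $\chi$ be smooth and equal to $1$ near $\mathcal C$.*

*Then there are $C,L$ with the following property. For $y\in Y$ and $k\ge1$ there is $K'\in H^1(\Omega)$, equal to $K(\cdot,y)$ outside $\operatorname{supp}\chi$, such that*
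$$\|e^{k\sigma(\cdot,y)/2}PK'\|_{L^2}\le C(N_{Lk}(y)+1).$$

*Proof.* Put $a=a_{Lk}(\cdot,y)$ with $L\ge1$, and let $K'=\chi G_1a+(1-\chi)K$. Then
$$PK'=\chi a+[P,\chi](G_1a-K).$$
The function $G_1a-K$ vanishes on $W$. On $\Omega\setminus\mathcal C$ it solves an equation with right side $a$, whose norm there is at most $e^{-cLk}N_{Lk}(y)$.

By (2.3), its $H^1$ norm near $\operatorname{supp}\nabla\chi$ is at most $Ce^{-c\vartheta Lk}(N_{Lk}(y)+1)$. The commutator is bounded from $H^1$ to $L^2$. So it suffices to take $c\vartheta L\ge\max\sigma$. ∎

### 4.3 Proof that $U=\Omega$

Suppose that $U\ne\Omega$. Then some small open geodesic ball $B_0\subset U$ has a boundary point $o\notin U$, and $o\in M$. We construct a good neighbourhood of $o$, which contradicts the definition of $U$.

**Step 1: negatively curved conformal metrics.** A conformal change of metric adds an arbitrary multiple of the metric to the second fundamental form of $\partial B_0$ at $o$. Choose one that makes the complement of $B_0$ strictly convex at $o$, and take its normal coordinates centred at $o=0$. Near $0$, the complement of $B_0$ then lies in a closed Euclidean ball $Z=\{|x+Re_n|\le R\}$. Put
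$$f(x)=|x+2Re_n|^2-4R^2.$$
Then $f(0)=0$, $\nabla f(0)\ne0$, and $f<0$ on $Z\setminus\{0\}$.

Using a cutoff at a small scale, extend the conformal metric from a neighbourhood of $0$ to a metric $\hat g$ on $\mathbb R^n$ that is Euclidean outside a small ball. It is $C^1$-close to the Euclidean metric, so $\nabla^2_{\hat g}f\ge\hat g$.

For $F=\tau(f+\mathrm{const})$, let $\tilde g=e^{2F}\hat g$. This metric is complete, because $f$ is bounded below. Its sectional curvature on a plane $\pi$ is
$$e^{-2F}\big(\operatorname{sec}_{\hat g}(\pi)-\operatorname{tr}_\pi\nabla^2F-|\nabla F|^2+|\nabla_\pi F|^2\big).$$
This is negative for large $\tau$. The function $\psi=e^{2F}$ has $\tilde g$-Hessian $2\psi(\nabla^2F+|\nabla F|^2\hat g)>0$. In both formulas the derivatives are those of $\hat g$.

Write $D_j=\{|x|<j\rho\}$ and $D=D_4$. Fix $\rho$ so small that $\overline D\subset M'$ and $\overline D\setminus Z\subset B_0$. We also require that, near $\overline D$, the metric $\hat g$ is conformal to $g$, $\nabla f\neq0$, and $P,Q$ have invertible matrix solutions $h,h'$.

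By (2.1) and the conformal transformation law of the Laplacian, $h^{-1}Ph$ and $h'^{-1}Qh'$ are smooth nonvanishing multiples of operators $\mathcal P$ and $\mathcal Q$ as in §3, for the metric $\tilde g$.

**Step 2: choices that do not depend on $\tau$.** Apply Lemma 4 in the $y$ variable, using Lemma 8, the set $Y_0=W$, and a tiny ball internally tangent to $B_0$ at $o$. This extends $K$ to $(\Omega\setminus\overline{D_1})\times O$, where $O\subset D_{1/2}$ is a ball about $0$. By unique continuation, the extension agrees with that of Lemma 8.

Choose a real $\theta_0\in C_c^\infty(O)$ equal to $1$ near $0$, and let $S=\operatorname{supp}\nabla\theta_0$. For small $c_1>0$, split $S$ into
$$S_1=S\cap\{f\ge-c_1\}\subset D\setminus Z\subset U,\qquad S_2=S\cap\{f\le-c_1\}.$$

Apply Lemma 4 again, now in the $x$ variable and with a still smaller tangent ball. This extends $K$ to $x\in O'$ and $y$ near $S$, where $O'\subset D_1$ is a ball about $0$. The extension agrees with that of Lemma 8 for $x$ in the connected set $O'\setminus Z$.

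Choose $0<c_2<c_1/4$ with $Z\cap\{f>-4c_2\}\subset O'$. Define the convex sets
$$\mathcal C=\overline{D_2}\cap\{f\le-4c_2\},\qquad\mathcal C'=D_3\cap\{f<-3c_2\}.$$
The sets $\Omega\setminus\overline{D_1}$, $D\setminus Z$ and $O'$ cover $\Omega\setminus\mathcal C$. So $K$ is a bisolution near $(\Omega\setminus\mathcal C)\times S_2$. Let $L$ be the constant of Lemma 9 for $\mathcal C$, $S_2$ and a cutoff supported in $\mathcal C'$.

Finally, let $V$ be a ball about $0$ such that $\theta_0=1$ and $f>-c_2$ on the ball of twice the radius.

**Step 3: $V$ is good.** Let $\varepsilon\in(0,1)$. Take $F=\tau(f+2c_2)$ and $\tilde\sigma=d_{\tilde g}^2/2$. We have $F<-\tau c_2$ on $\mathcal C'$, and $F>\tau c_2$ on the double of $V$. So we can fix $\tau$ large enough that
$$\tilde\sigma\le(\varepsilon/L)\sigma\ \text{ on }\mathcal C'\times S_2,\qquad\tilde\sigma\ge\sigma\ \text{ on }D\times V.\tag{4.3}$$

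Take $\chi_0\in C_c^\infty(D)$ equal to $1$ near $\overline{D_1}$, and set
$$a^0=\mathcal P\big((1-\chi_0(x))\,(h\otimes h')^{-1}K\big)\quad\text{on }D\times O.$$
Then $\mathcal Qa^0=0$. Let $n_k$ be as in Proposition 5, for the metric $\tilde g$.

For $w\in H_0^2(D)$, put $K'=(1-\chi_0)K+(h\otimes h')w$. Then $PK'$ represents $y$ and is supported in $\overline D$. There it equals $a^0+\mathcal Pw$ up to a bounded invertible factor. Conversely, by elliptic regularity, every function $K'$ produced by Lemma 9 with $\operatorname{supp}\chi\subset D$ has this form. Therefore, for large $k$,
$$N_k\le Cn_k\ \text{ on }V,\qquad n_k\le C(N_{\varepsilon k}+1)\ \text{ on }S_2,\qquad n_k\le C(N_{L'k}+1)\ \text{ on }S_1.$$
The first two bounds use (4.3). For the third, cover $S_1$ by the interiors of finitely many small closed balls in $D\cap U$, and apply Lemmas 8 and 9 to each. The constants $C$ and $L'$ may depend on $\tau$, but not on $\lambda$ or $k$.

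Since $\inf_V\psi>\sup_{S_2}\psi$, Proposition 5 gives
$$N_k(V)\le Ce^{-c\lambda}N_{\varepsilon k}(M')+C_\lambda\big(N_{L'k}(S_1)+1\big)\qquad(k\ge k_0(\lambda)).$$
Fix $\lambda$ with $Ce^{-c\lambda}\le\varepsilon/2$. The compact set $S_1$ lies in a good set. Apply (4.2) to that set with a parameter smaller than both $\varepsilon/L'$ and $\varepsilon/(2C_\lambda)$. This yields (4.2) for $V$.

Since $V$ was chosen independently of $\varepsilon$, it is good. Hence $U=\Omega$.

### 4.4 Extracting the gauge

By compactness, $M'$ is good. Take $\varepsilon=\frac12$ in (4.2). Since $N_{k/2}(M')\le N_k(M')<\infty$, we can absorb the last term and obtain
$$N_k(M')\le Ck^{n/4}.\tag{4.4}$$

Put $\gamma_k(y)=\int a_k(x,y)\,dx$. By Cauchy–Schwarz, $|\gamma_k(y)|\le Ck^{-n/4}N_k(y)$. So a subsequence converges weakly in $L^2(M')$ to some $\gamma$.

For $F\in L^2(W;\mathbb C^\nu)$ let $u_j=(P_j^t)^{-1}F$. Because $a_k$ represents $y$,
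$$u_2(y)=\int a_k(x,y)^tu_1(x)\,dx.$$
The function $u_1$ lies in $L^2(\Omega)$ and is continuous near $\overline{M'}$. Hence, uniformly in $y\in M'$,
$$|u_2(y)-\gamma_k(y)^tu_1(y)|\le N_k(y)\Big(\int|u_1(x)-u_1(y)|^2e^{-k\sigma}dx\Big)^{1/2}=o(k^{-n/4})N_k(y).$$
By (4.4), it follows that
$$u_2=\gamma^tu_1\quad\text{on }M',\ \text{for every }F.\tag{4.5}$$

The solutions $u_j$ have the Runge property on any small closed ball $\overline B\subset M'$. Indeed, suppose $v\in L^2(B)$ annihilates all of them. Then $P_j^{-1}v$ vanishes on $W$, and hence outside $\overline B$. So $v$ annihilates every $P_j^t$-solution defined near $\overline B$. By §2.1, the $u_j$ therefore realize every value and gradient at a given point, when expressed in any solution frame.

Fix a point of $M'$. Choose $\nu$ sources whose solutions $u_1$ form a matrix $h_1$ that is invertible there, and let $h_2$ be the corresponding matrix of solutions $u_2$. By (4.5), $\gamma^t=h_2h_1^{-1}\in W^{1,p}$ near the point. The values of the $u_2$ fill $\mathbb C^\nu$, so $\gamma$ and $h_2$ are invertible.

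For every $F$, the function $w=h_1^{-1}u_1=h_2^{-1}u_2$ solves both normal forms $\Delta w+B_j\cdot\nabla w=0$. Finitely many such $w$ have spanning gradients near the point, so $B_1=B_2$ there.

By (2.1), the coefficient pairs of $P_1^t$ and $P_2^t$ agree after the gauge transformations $h_1$ and $h_2=\gamma^th_1$. Transposing gives $(A_2,q_2)=(A_1^\gamma,q_1^\gamma)$.

Finally, $u_1=u_2$ on $U_0\cap M'$ by (4.1). Thus $\gamma=I$ there, and by continuity on $\partial M$. ∎

## 5. Reconstruction: proof of Theorem 2

We use a form of Tikhonov regularization (see [8]) in which the solutions are also unknowns. Write $\Lambda$ for the measured map. Parametrize trial coefficients by $c=(A,V)$, where $V=q+A\cdot A\in L^{p_*}$. The form $\mathfrak h_c$ is affine in $c$. Note that $p_*>2$.

Let $\phi_j$ and $e_j$ be the $L^2$-normalized Neumann and Dirichlet eigenfunctions of $-\Delta_g$ on $M$, in order of increasing eigenvalue. Their $C^2$ norms grow at most polynomially in $j$. For $w\in H_0^1(M)$ put
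$$R_{jl}(c,w)=\mathfrak h_c(\phi_j,\phi_l)+\int_Mw\,(-\Delta\phi_l+2iA\cdot\nabla\phi_l+V\phi_l)-\langle\Lambda\phi_j,\phi_l\rangle.$$
If $\operatorname{div}A=0$ in the interior, this equals $\mathfrak h_c(\phi_j+w,\phi_l)-\langle\Lambda\phi_j,\phi_l\rangle$.

**The procedure.** At stage $m$, let $A$ and $V$ range over the restrictions to $M$ of linear combinations of Hodge eigenforms and eigenfunctions on $\Omega$ with eigenvalue at most $4^m$. Let $w_1,\dots,w_m$ range over the span of the $e_l$ with eigenvalue at most $4^m$. Minimize, to within $1/m$,
$$J_m=\|A\|_{L^p}^2+\|V\|_{L^{p_*}}^2+\sum_{j\le m}2^{-j}\|\nabla w_j\|_{L^2}^2+m\sum_{j,l\le m}|R_{jl}(c,w_j)|^2+m\sum_{l\le m}\Big|\int_MA\cdot\nabla e_l\Big|^2.\tag{5.1}$$
This is an explicit coercive, locally Lipschitz function of finitely many variables, so a finite grid search suffices. From the minimizer $(A_m,V_m)$, output $A_m$ and $q_m=V_m-A_m\cdot A_m$.

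**Exact configurations.** Call $(c,(w_j)_{j\ge1})$ *exact* if $\operatorname{div}A=0$ and all $R_{jl}(c,w_j)$ vanish. Exact configurations exist: replace the true magnetic potential by $A+d\varphi$, where $\varphi\in W_0^{1,p}$ solves $\Delta\varphi=-\operatorname{div}A$.

In any exact configuration,
$$\mathfrak h_c(\phi_j+w_j,v)=\langle\Lambda\phi_j,v\rangle\qquad\text{for all }v\in H^1(M).$$
If $v\in H_0^1$ solves the transposed equation, this gives $\mathfrak h_c(\phi_j,v)=0$ for all $j$. The zero extension of $v$ is then a solution on $\Omega$, so $v=0$ by unique continuation.

Thus $0$ is not a Dirichlet eigenvalue for $c$, and $\Lambda_c=\Lambda$. By Theorem 1, $c$ is gauge equivalent to the true coefficients. Also $\|w_j\|_{H^1}$ grows at most polynomially. Let $J_*$ be the infimum over exact configurations of
$$J_\infty=\|A\|_{L^p}^2+\|V\|_{L^{p_*}}^2+\sum_j2^{-j}\|\nabla w_j\|_{L^2}^2.$$

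**Upper bound.** Given an exact configuration, truncate each $w_j$ spectrally. Apply to the zero extension of $c$ a smooth spectral cutoff at frequency $2^m$, and call the result $c^m$. Then $c^m\to c$ in $L^p\times L^{p_*}$.

Zero extension maps $H^1(M)$ into $H^{1/4}(\Omega)$, so
$$\Big|\int_M(c^m-c)F\Big|\le C2^{-m/4}\|F\|_{H^1(M)}.$$
The $L^2$ truncation error in $w_j$ is at most $2^{-m}\|\nabla w_j\|_{L^2}$. Hence every residual in (5.1) is $O(m^C2^{-m/4})$. It follows that $\limsup_m\min J_m\le J_*$.

**Convergence.** The approximate minimizers are therefore bounded, and each residual tends to zero. Any subsequence has a further subsequence along which $A_m$, $V_m$ and each $w_j$ converge weakly. By Rellich's theorem the $w_j$ converge strongly in $L^2$, so the limit is exact.

The limit thus has $J_\infty\ge J_*$. Lower semicontinuity now forces $\|A_m\|_{L^p}$ and $\|V_m\|_{L^{p_*}}$ to converge to the norms of their limits. By uniform convexity, the convergence is strong.

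Every subsequence of $(A_m,q_m)$ thus has a further subsequence converging in $L^p\times L^{p_*}$ to a gauge transform of the true pair. Scalar gauge transformations fix $q$ and $dA$, so Theorem 2 follows. ∎

The proof is unchanged if the data used at stage $m$ have errors of size $O(m^{-2})$.

## 6. The cylinder: proof of Proposition 3

Normalize $\mathbb T^d=\mathbb R^d/2\pi\mathbb Z^d$, and let $M\subset\{|x_1|<R\}$. Put
$$X=\{|x_1|<R+1\},\qquad Z_\pm=\{R<\pm x_1<R+1\},\qquad Z=Z_+\cup Z_-.$$
For $m\in\mathbb Z^d\setminus\{0\}$ and $N\in\mathbb N$, put $\omega=m/|m|$, $\zeta=(1,i\omega)$ and $\tau=N|m|$. Then
$$H_\tau:=e^{-\tau\zeta\cdot x}H_{A,q}e^{\tau\zeta\cdot x}=H_{A,q}-2\tau T,\qquad T=\zeta\cdot(\nabla+iA).$$

Let $\Pi_N$ be the orthogonal projection in $L^2(Z)$ onto the closure of $\{w|_Z:w\in H^1(X),\ H_\tau w=0\}$. It is determined by $\Lambda_{A,q}$. Indeed, the restrictions to $X\setminus M$ of solutions of $H_{A,q}u=0$ are exactly the harmonic functions whose Cauchy data on $\partial M$ lie on the graph of $\Lambda_{A,q}$.

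We claim that $\Pi_N$ converges strongly to the projection $\Pi$ onto
$$\mathcal T=\{a|_Z:a\in L^2(X),\ Ta=0\}.$$
We use the Carleman estimate of [14] for bounded potentials and the weights $\pm x_1$. In semiclassical Sobolev norms with parameter $1/\tau$, it gives
$$\|w\|_{H^1_{scl}}\le C\tau^{-1}\|H_\tau w\|_{H^{-1}_{scl}}\qquad(w\in C_c^\infty(X),\ \tau\text{ large}).\tag{6.1}$$
By duality, $H_\tau w=F$ is solvable in $X$ with the same bound.

First let $w_N$ be solutions that are bounded in $L^2(Z)$. Applying (6.1) to a cutoff of $w_N$ bounds $w_N$ in $L^2(X)$ and $\tau^{-1}\nabla w_N$ in $L^2(M)$. The latter tends weakly to zero. Thus $Tw_N=(2\tau)^{-1}H_{A,q}w_N\to0$ in distributions, and all weak limits of $w_N|_Z$ lie in $\mathcal T$.

Conversely, let $Ta=0$. A partition of unity, translation and mollification give $a_j\in C^\infty(\overline X)$ with $a_j\to a$ and $Ta_j\to0$ in $L^2$. For fixed $j$, we have $\tau^{-1}H_{A,q}a_j\to0$ in $H^{-1}_{scl}$, as one sees by approximating $Aa_j$ in $L^2$ by smooth fields. Solvability then gives $\Pi_N(a|_Z)\to a|_Z$. These two facts prove the claim.

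On each leaf $\{(x_1,x'+t\omega)\}$, with $t$ taken modulo $2\pi|m|$, convolve $-i\zeta\cdot A$ with the Cauchy kernel
$$\big[2\pi|m|\big(1-e^{-(x_1+it)/|m|}\big)\big]^{-1}.$$
This gives a bounded solution $v$ of $\zeta\cdot\nabla v=-i\zeta\cdot A$ that tends to $0$ as $x_1\to-\infty$.

Let $\mathcal B$ be the closed affine space of those $a\in L^2(Z)$ such that:

- on $Z_-$, the function $a-1$ has only Fourier modes $\ell$ with $\omega\cdot\ell>0$;
- on $Z_+$, the function $a$ has only modes with $\omega\cdot\ell\le0$.

On the mode $\ell$, the operator $\zeta\cdot\nabla$ acts as $\partial_1-\omega\cdot\ell$. Hence $e^{\pm v}\in\mathcal B$. If $a\in\mathcal T\cap\mathcal B$, then $ae^{-v}$ lies in $\mathcal B$ and is annihilated by $\zeta\cdot\nabla$ in $X$, so it equals $1$. Thus $\mathcal T\cap\mathcal B=\{e^v|_Z\}$. Von Neumann's alternating projection theorem gives
$$e^v|_Z=\lim_{j\to\infty}(\Pi_{\mathcal B}\Pi)^j1,\qquad\Pi=\lim_{N\to\infty}\Pi_N,\tag{6.2}$$
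where $\Pi_{\mathcal B}$ is the nearest-point projection onto $\mathcal B$.

Write $\hat A(\mu,\ell)=\int e^{-\mu t}A_\ell(t)\,dt$, where the subscript denotes the toroidal Fourier coefficient. For $\mu=\omega\cdot\ell<0$ and $R<x_1<R+1$, solving the ODE for $v_\ell$ gives
$$\zeta\cdot\hat A(\mu,\ell)=\frac i\mu\,e^{-\mu x_1}\Big(\frac{\partial_1e^v}{e^v}\Big)_\ell(x_1).\tag{6.3}$$

The directions $m/|m|$ are dense, so continuity gives the left side for every unit vector $\omega$ with $\omega\cdot\ell<0$. Fix $\ell\ne0$ and $-|\ell|<\mu<0$. Since $d\ge2$, the vectors $(1,i\omega)$ with $\omega\cdot\ell=\mu$ span the annihilator of $(\mu,i\ell)$. So (6.3) determines
$$\widehat{dA}(\mu,\ell)=(\mu,i\ell)\wedge\hat A(\mu,\ell).$$
This function is entire in $\mu$. Its Taylor series and Fourier inversion give $(dA)_\ell$. ∎
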